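\documentclass[12pt,a4paper]{article}

\usepackage[margin=20mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{Theorem}{Theorem}
\newtheorem{Observation}[Theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Simulated annealing is half-optimal for independent sets\\ in random and large-girth regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Local algorithms find independent sets of size about $\frac{\ln d}{d}n$ in random $d$-regular graphs, which is half of the optimum. We prove that simulated annealing, started from the empty set, needs exponential time to do better. For $1<c\le 2$ and large $d$, it reaches size $c\frac{\ln d}{d}n$ within $T$ steps with probability at most $T\exp\big(-(\frac{(c-1)^2}{2}-o_d(1))\frac{\ln^2 d}{d}n\big)$. This holds for every cooling schedule with fugacities between $1$ and $\exp(\ln^{4/3}d)$, and also when the graph is conditioned to have large girth. The same bound holds in $G(n,p)$, where we show that the exponent is exact. For denser graphs, including $G(n,1/2)$, we prove failure in polynomial time however low the temperature gets.
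\end{abstract}

\section{Introduction}

The lower bounds on the independence ratio of large-girth regular graphs come from local algorithms, and the upper bounds come from random regular graphs. For small degrees the two are close. In 2016, Cs\'oka \cite{Csoka} gave local algorithms with ratios $0.44533$ for $d=3$ and $0.40407$ for $d=4$, leaving gaps of about $0.01$. For large degrees they differ by a factor of two, and a central question is whether any efficient algorithm can enter this gap. It goes back to Karp \cite{Karp}, who raised it for dense random graphs in 1976.

In 1981, Bollob\'as \cite{Bollobas81} proved that the independence ratio of random $d$-regular graphs is at most $2\ln d/d$. In 1992, Frieze and {\L}uczak \cite{FL} showed that this is asymptotically correct as $d\to\infty$. In 1983, Shearer \cite{Shearer} proved the lower bound $(1-o_d(1))\ln d/d$ for all triangle-free $d$-regular graphs. In 2014, Gamarnik and Sudan \cite{GS} showed that local algorithms miss the optimum by a constant factor, and Rahman and Vir\'ag \cite{RV} showed that they stop at $(1+o_d(1))\ln d/d$. In 2020, Wein \cite{Wein} obtained the same threshold for low-degree polynomials on $G(n,d/n)$. In 2025, Huang and Sellke \cite{HS} extended this to degree $o(n)$ and to all constant success probabilities.

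These negative results use stability: a small change in the input causes a small change in the output. Simulated annealing \cite{KGV} is stable if it runs for $O(n)$ steps, because then it is essentially a local algorithm. After polynomially or exponentially many steps, every vertex can be influenced by the whole graph, and no such stability is known.

In 1992, Jerrum \cite{Jerrum} proved that the Metropolis process on $G(n,1/2)$ needs superpolynomial time to exceed half of the optimum from \emph{some} initial state. He asked about the natural initial state, the empty set. In 2015, Coja-Oghlan and Efthymiou \cite{CE} proved exponentially slow mixing on sparse random graphs, which is again a statement about the worst initial state. In 2023, Chen, Mossel and Zadik \cite{CMZ} answered Jerrum's question for $G(n,1/2)$ in a wide range of temperatures, also in the presence of a planted solution. Chen, Mikulincer, Reichman and Wein \cite{CMRW} gave lower bounds for annealing on specially constructed graphs. As far as we know, the problem with the empty initial state has remained open for sparse random graphs, even at a fixed temperature.

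We solve it for large degrees, for all cooling schedules with fugacity at most $\exp(\ln^{4/3}d)$. This bound exceeds every power of $d$, and at this fugacity the stationary distribution is already concentrated on almost maximum independent sets. We find that annealing reaches $(1-o_d(1))\frac{\ln d}{d}n$ in linear time, and needs exponential time to reach $(1+\eps)\frac{\ln d}{d}n$. For constant $d$, we could not remove the bound on the fugacity. We also do not settle the question in \cite{Csoka} of whether random regular graphs have the lowest independence ratio among large-girth graphs.

\smallskip

The proof builds on three earlier ideas. The gates below are a variant of Jerrum's gateways \cite{Jerrum}. The use of reversibility together with a birth and death chain is due to Chen, Mossel and Zadik \cite{CMZ}. Our chains are a variant of Wein's forbidden structures \cite{Wein}. We add two observations. The first is a pointwise bound on the distribution of the process, which survives cooling and does not get worse with time. The second is that, just above half of the optimum, the sets leading to a large independent set are not substantially more numerous than the large independent sets themselves. Hence a low temperature can help only in a narrow range of sizes.

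\section{Results on the independence ratio}

We treat two random graphs together. In the \emph{regular model}, $G$ is a uniformly random simple $d$-regular graph on $n\ge d^4$ vertices. In the \emph{binomial model}, $G=G(n,p)$ with $p\le 1/2$, and we put $d=-n\ln(1-p)$. In both cases, let
\[
L=\ln d,\qquad N=\frac nd\ge 1,\qquad \Phi=L^2N,\qquad \Lambda=\exp(L^{4/3}),\qquad W=\exp(L^{9/10}).
\]
Thus half of the optimum is about $LN$. Throughout, $d$ is sufficiently large, and the constants in $O(\cdot)$ do not depend on $d$ or $n$. A vertex is \emph{free} for an independent set $I$ if it is not in $I$ and has no neighbor in $I$.

First, we define the process. A \emph{cooling schedule} is a sequence of fugacities $1\le\lambda_1\le\lambda_2\le\dots$. We also allow a positive weight function $w$ on the independent sets, such that $w(\emptyset)=1$ and adding a vertex changes $w$ by a factor between $1/W$ and $W$. Put $\pi_t(I)=w(I)\lambda_t^{|I|}$. The process starts from $I_0=\emptyset$, and $I_t$ is obtained from $I=I_{t-1}$ by the following two moves.
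\begin{itemize}
\item \emph{Metropolis move.} Choose a uniformly random vertex $v$. If $J=I\triangle\{v\}$ is independent, then move to $J$ with probability $\min(1,\pi_t(J)/\pi_t(I))$.
\item \emph{Plateau move.} Apply a Markov kernel on the independent sets which keeps the size, replaces at most $N$ vertices, and has $w$ as an invariant measure.
\end{itemize}
The schedule, the weights and the kernels may depend on $G$ in any way, but they are fixed before the run. \emph{Plain annealing} is the usual algorithm, where $w\equiv1$ and the plateau moves do nothing.

\begin{Theorem}\label{main}
For every $1<c\le2$ and $\eps>0$ there is a $d_0$ such that the following holds in both models for all $d\ge d_0$. If $T\ge1$ and $\lambda_T\le\Lambda$, then
\[
\PP\Big(\max_{t\le T}|I_t|\ge c\,\frac{\ln d}{d}\,n\Big)\le T\exp\Big(-\Big(\frac{(c-1)^2}{2}-\eps\Big)\frac{\ln^2d}{d}\,n\Big).
\]
The probability is taken over the graph and the run.
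\end{Theorem}

For fixed $d$, Markov's inequality shows that on all but an exponentially small fraction of the graphs, an exponentially long run succeeds with exponentially small probability.

We start with an observation that holds in every graph. It says that if all small independent sets have many free vertices, then the process never prefers a particular large set by much.

\begin{Observation}\label{spread}
Let $G$ be a simple graph on $n$ vertices and let $k\ge1$. Assume that for each $j<k$, every independent set of size $j$ has at least $u_j$ free vertices, where $0<u_j\le n-kW$. Then for every $t\ge1$ and every independent set $I$ with $|I|\ge k$,
\[
\PP(I_t=I)\le W^{3|I|}\,\lambda_t^{|I|-k}\,\frac{k!}{u_0u_1\cdots u_{k-1}}.
\]
\end{Observation}

\begin{proof}
For $0\le j\le k$, let $m_j=u_0\cdots u_{j-1}/(j!\,W^{2j})$. We call a distribution $P$ on the independent sets \emph{$\lambda$-bounded} if there are numbers $F(0)\ge\dots\ge F(k)\ge0$ such that, with $F(j)=F(k)$ for $j>k$,
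\begin{equation}\label{bounded}
P(I)\le w(I)\lambda^{|I|}F(|I|)\quad\text{for all }I,
\qquad\qquad
\sum_{j=0}^k m_j\lambda^jF(j)=1 .
\end{equation}
The initial distribution is $\lambda_1$-bounded, with $F(0)=1$ and $F(j)=0$ for $j\ge1$. We check that each part of the process preserves boundedness.

If the fugacity is raised from $\lambda$ to $\lambda'$, then we replace $F(j)$ with $F(j)(\lambda/\lambda')^j$ for $j\le k$. This sequence is non-increasing, and the sum in \eqref{bounded} is unchanged. The bound on $P(I)$ stays the same for $|I|\le k$, and it can only increase for $|I|>k$.

A plateau move preserves the restriction of $w$ to the sets of each size. Therefore, \eqref{bounded} remains true with the same $F$.

Now let $Q$ be the kernel of a Metropolis move. It is reversible with respect to $\pi(I)=w(I)\lambda^{|I|}$, so
\[
\sum_J P(J)Q(J,I)\le\pi(I)\sum_J Q(I,J)F(|J|).
\]
From a set of size $j<k$, the move adds a vertex with probability at least $\alpha_j=u_j/(Wn)$. We put $\alpha_k=0$. From a set of size $j\le k$, it removes a vertex with probability at most $\delta_j=jW/(\lambda n)$. Write $D_j=F(j)-F(j+1)\ge0$ and $D_{-1}=0$. For $|I|=j\le k$ we get
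\[
\sum_J Q(I,J)F(|J|)\le F'(j):=F(j)-\alpha_jD_j+\delta_jD_{j-1}.
\]
For $|I|>k$ the same sum equals $F(k)$, and $0\le F(k)\le F'(k)$. For $j<k$ we have $\alpha_j+\delta_{j+1}\le(u_j+kW)/n\le1$, and hence
\[
F'(j)-F'(j+1)=(1-\alpha_j-\delta_{j+1})D_j+\delta_jD_{j-1}+\alpha_{j+1}D_{j+1}\ge0 .
\]
Finally, $m_j\lambda^j\alpha_j=m_{j+1}\lambda^{j+1}\delta_{j+1}$ for $j<k$, so replacing $F$ with $F'$ does not change the sum in \eqref{bounded}.

Thus the distribution of $I_t$ is $\lambda_t$-bounded. The sum in \eqref{bounded} gives $F(k)\le1/(m_k\lambda_t^k)$, and we have $w(I)\le W^{|I|}$. The claim follows.
\end{proof}

Next, we collect what we need about the random graph. We use the following sizes:
\[
k_0=\lfloor(L-3\ln L)N\rfloor,\qquad
b=\lceil L^{3/5}N\rceil,\qquad
a=\lceil LN\rceil+b,\qquad
k_1=a+2b,\qquad
K=\lceil cLN\rceil .
\]
For large $d$ we have $k_0<k_1<K$ and $k_1-k_0=O(L^{3/5}N)$. From now on, let $u_j=\frac n2e^{-j/N}$.

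In the regular case, we calculate in the configuration model \cite{Bollobas80}, where each vertex has $d$ half-edges and these are paired uniformly at random. We condition on simplicity only at the end. The following estimates are proved in the Appendix.

\begin{Observation}\label{graph}
Both in the configuration model and in the binomial model, there is an event $\cE$ of probability at least $1-e^{-5\Phi}$ with the following properties.
\begin{enumerate}
\item[(a)] On $\cE$, every independent set of size $j\le k_0$ has at least $u_j$ and at most $4u_j$ free vertices.
\item[(b)] Let $R$ be a fixed set of pairs of distinct vertices, all inside a set of at most $L^2N$ vertices. The probability that $\cE$ holds and no pair in $R$ is an edge is at most $\exp(-|R|/N+N)$.
\end{enumerate}
\end{Observation}

We call an independent set $J$ of size $k_1$ a \emph{gate} if there is a sequence of independent sets $J_0,J_1,\dots,J_r=J$ with
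\[
|J_0|=K,\qquad |J_i|\ge k_1,\qquad |J_{i+1}\setminus J_i|\le b\qquad\text{for all }i.
\]
There is no restriction on the length $r$. The expected number of independent sets of size $K$ is roughly $\exp((c-c^2/2)\Phi)$. We show that the number of gates obeys the same bound, although a gate has only about half of the optimal size.

\begin{Observation}\label{gates}
There is an event $\cE'\subseteq\cE$ of probability at least $1-2e^{-5\Phi}$ such that the number $Z$ of gates satisfies
\[
\EE\big(Z\,1_{\cE'}\big)\le\exp\Big(\Big(c-\frac{c^2}{2}\Big)\Phi+O(L^{8/5}N)\Big).
\]
\end{Observation}

\begin{proof}
A \emph{chain of length $m$} consists of an independent set $S_0$ of size $K$ and of sets $A_1,B_1,\dots,A_m,B_m$ with the following properties. With $S_i=S_{i-1}\cup B_i$, we have
\[
A_i\subseteq S_{i-1},\qquad |A_i|=a,\qquad B_i\cap S_{i-1}=\emptyset,\qquad |B_i|=b,
\]
and there is no edge between $A_i$ and $B_i$.

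Let $h=\lceil L\rceil$ and $m\le h$. Then $|S_m|\le K+hb\le L^2N$. A chain of length $m$ prescribes $\binom K2+mab$ non-edges. These pairs are distinct, because a pair between $A_i$ and $B_i$ lies in $S_i$ but not in $S_{i-1}$. By Observation~\ref{graph}(b), the expected number of chains of length $m$, counted only on $\cE$, is at most
\[
\binom nK\exp\Big(-\frac1N\binom K2+N\Big)\rho^m,
\qquad\text{where}\qquad
\rho=\binom{\lfloor L^2N\rfloor}{a}\binom nb e^{-ab/N}.
\]
We use the inequality $\sum_{i\le y}\binom xi\le(ex/y)^y$. It gives $\binom nK\le e^{KL}$, so the factor before $\rho^m$ is at most $\exp\big((c-c^2/2)\Phi+O(LN)\big)$. It also gives $\binom nb\le e^{bL}$. Since $a\ge LN+b$, we obtain
\[
\ln\rho\le a\ln(eL)+bL-\frac{ab}{N}\le O(LN\ln L)-\frac{b^2}{N}\le-\frac12L^{6/5}N .
\]
In particular, $\rho^h\le\exp(-L^{1/5}\Phi/2)$. So for large $d$, the probability that $\cE$ holds and a chain of length $h$ exists is at most $e^{-5\Phi}$. Let $\cE'$ be the event that $\cE$ holds and no such chain exists.

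Now take a gate $J$ with its sequence $J_0,\dots,J_r$. We walk along the sequence and build a chain, starting from $S_0=J_0$. We maintain that the current set has fewer than $b$ vertices outside the current $S_m$. The next set $J_i$ then has fewer than $2b$ vertices outside $S_m$. If it has at least $b$, then we choose $b$ of them as $B_{m+1}$, and we choose $a$ vertices of $J_i\cap S_m$ as $A_{m+1}$. This is possible because $|J_i|\ge a+2b$. Since $J_i$ is independent, we obtain a chain of length $m+1$, and $J_i$ has fewer than $b$ vertices outside $S_{m+1}$.

On $\cE'$, we finish with a chain of length $m<h$. The gate is the union of at most $k_1$ vertices of $S_m$ and fewer than $b$ other vertices. Hence each chain accounts for at most
\[
(eL)^{k_1}e^{bL}=\exp\big(O(L^{8/5}N)\big)
\]
gates. Summing the expected numbers of chains over $m<h$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
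Fix a simple graph in $\cE'$. We have $u_j\le n/2$ and $k_0W\le n/2$, so Observation~\ref{spread} applies with $k=k_0$. Moreover,
\[
\ln\frac{k_0!}{u_0\cdots u_{k_0-1}}\le k_0\ln\frac{2k_0}{n}+\frac{k_0^2}{2N}=-\frac\Phi2+O(LN\ln L).
\]
For sets of size $k_1$, the other two factors in Observation~\ref{spread} are small on the scale of $\Phi$:
\[
3k_1\ln W+(k_1-k_0)\ln\Lambda=O(L^{19/10}N)+O(L^{29/15}N).
\]
Therefore, every gate $J$ and every $t\le T$ satisfy
\begin{equation}\label{onegate}
\PP(I_t=J\mid G)\le\exp\Big(-\frac\Phi2+O(L^{29/15}N)\Big).
\end{equation}

One step of the process changes the size by at most one, and removes at most $N+1\le b$ vertices. Suppose that the process reaches size $K$ by time $T$. Take the first such time, and follow the run backwards until the size is $k_1$. This sequence shows that the process has visited a gate. So the conditional probability of reaching size $K$ is at most $TZ$ times the right-hand side of \eqref{onegate}.

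We average over the graph, using Observation~\ref{gates} and the identity $c-\frac{c^2}{2}-\frac12=-\frac{(c-1)^2}{2}$. The probability that the graph is simple and the process reaches size $K$ by time $T$ is at most
\[
2e^{-5\Phi}+T\exp\Big(-\frac{(c-1)^2}{2}\Phi+O(L^{29/15}N)\Big).
\]
Since $L^{29/15}N=L^{-1/15}\Phi$, this proves the theorem in the binomial model.

By McKay's formula \cite{McKay}, for $d=o(n^{1/3})$ the configuration model is simple with probability $\exp\big((1-d^2)/4+o(1)\big)$. For large $d\le n^{1/4}$ this is at least $e^{-d^2}\ge e^{-N}$. Conditioned on simplicity, the graph is uniformly random. The conditioning costs a factor of at most $e^N$, which is absorbed in the error term.
\end{proof}

For fixed $d$ and $g$, a random $d$-regular graph has girth at least $g$ with probability bounded away from zero as $n\to\infty$ \cite{Bollobas80}. Hence, for large $n$, Theorem~\ref{main} also holds for a uniformly random $d$-regular graph of girth at least $g$.

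We note that the allowed fugacities are high enough to find almost optimal sets, given unlimited time. With high probability, the independence number is $O(LN)$, so there are $\exp(O(\Phi))$ independent sets. In the stationary distribution of plain annealing at fugacity $\Lambda$, the sets that miss the optimum by more than $L^{7/10}N$ vertices therefore have total probability at most $\exp\big(O(\Phi)-L^{1/30}\Phi\big)$.

\section{Results on sharpness and on lower temperatures}

We now show that the threshold in Theorem~\ref{main} is exact, and that in the binomial model the exponent is exact as well. In particular, to leading order, the exponent does not depend on the schedule.

\begin{Theorem}\label{sharp}
Consider plain annealing with any cooling schedule, and let $d$ be large.
\begin{enumerate}
\item[(i)] On every simple graph in $\cE$, the expected time to reach size $k_0=\lfloor(\ln d-3\ln\ln d)\,n/d\rfloor$ is at most $n$.
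\item[(ii)] Let $1<c\le2$. In the binomial model, size $c\frac{\ln d}{d}n$ is reached within $n^2$ steps with probability at least $\exp\big(-\frac{(c-1)^2}{2}\Phi-O(LN\ln L)\big)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
For $j\le k_0$ we have $u_j\ge L^3N/2$. So while the size is $j<k_0$, its expected increment is at least $(u_j-j)/n\ge L^3N/(4n)$. By optional stopping, the expected time to reach $k_0$ is at most $4nk_0/(L^3N)\le n$. This proves (i).

For (ii), fix a graph in $\cE$. Let the current set have size $j<K$ and $U$ free vertices, and let $v$ be one of them. In each step, $v$ is added with probability $1/n$, and the set changes with probability at most $(U+j)/n$. Hence the probability that the next change is the addition of $v$, and that it occurs within $n$ steps, is at least
\[
\frac1n\sum_{i<n}\Big(1-\frac{U+j}{n}\Big)^i\ge\frac{1}{2(U+j)}\ge\frac{1}{10\,u_{\min(j,k_0)}}.
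\]
Here we used Observation~\ref{graph}(a), the inequality $K\le u_{k_0}$, and the fact that a vertex which is free for a set is free for all of its subsets.

An independent set of size $K$ can be built in $K!$ orders. So the probability that the first $K$ changes build exactly this set, within $n^2$ steps, is at least
\[
K!\prod_{j<K}\frac{1}{10\,u_{\min(j,k_0)}}
=\exp\Big(-KL+\frac{k_0^2}{2N}+\frac{(K-k_0)k_0}{N}+O(LN\ln L)\Big)
=\exp\Big(-\frac\Phi2+O(LN\ln L)\Big).
\]
These events are disjoint for different sets. The expected number of independent sets of size $K$, counted only on $\cE$, is at least
\[
\binom nK\Big(e^{-\binom K2/N}-e^{-5\Phi}\Big)\ge\exp\Big(\Big(c-\frac{c^2}{2}\Big)\Phi-O(LN\ln L)\Big).
\]
The product of the two estimates gives (ii).
\end{proof}

When the degree grows fast enough with $n$, the bound on the fugacity can be dropped.

\begin{Theorem}\label{cold}
Fix $c>1$, and let $n\to\infty$ in either model with $\ln d\ge(\ln n)^{4/5}$. For every cooling schedule, with no upper bound on the fugacities, the probability of reaching size $c\frac{\ln d}{d}n$ within $\exp(\frac12\ln^{4/3}d)$ steps tends to zero. This number of steps is superpolynomial in $n$.
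\end{Theorem}

\begin{proof}
We may assume $c\le2$. We couple the process with the one that uses the schedule $\min(\lambda_t,\Lambda)$, the same weights and the same plateau moves. When $\lambda_t>\Lambda$, both processes accept every possible addition, and both accept a removal with probability at most $W/\Lambda$. So they separate within $T$ steps with probability at most $TW/\Lambda$. For $T=\lfloor\sqrt\Lambda\rfloor$, this tends to zero, and so does the bound of Theorem~\ref{main} with $\eps=(c-1)^2/4$.
\end{proof}

For $G(n,1/2)$ we have $LN=(1+o(1))\log_2n$, and we can pass to the complement. Thus, in Jerrum's original setting, annealing from the empty set with any cooling schedule fails with high probability to find a clique of size $(1+\eps)\log_2n$ in polynomial time.

\section*{Appendix}

We prove Observation~\ref{graph}.

\subsection*{The number of free vertices}

Fix a set $I$ of size $j\le k_0$, condition on its being independent, and let $U$ be the number of its free vertices. In the binomial model, $U$ is binomial with parameters $n-j$ and $e^{-j/N}$.

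In the configuration model, the partners of the half-edges of $I$ form a uniformly random $dj$-element subset of the other $d(n-j)$ half-edges. A vertex outside $I$ is free if this subset avoids its half-edges, which has probability
\[
\prod_{i<d}\Big(1-\frac{dj}{d(n-j)-i}\Big)=\big(1+O(L^2/d)\big)e^{-j/N}.
\]
The membership indicators of a uniformly random subset of given size are negatively associated, and so are decreasing functions of disjoint groups of them \cite{JP}. Hence $U$ satisfies the usual Chernoff bounds \cite{DR}.

In both models, the mean $\mu$ of $U$ is between $0.9$ and $1.1$ times $ne^{-j/N}$, and $ne^{-j/N}\ge L^3N$. Therefore,
\[
\PP\big(U\notin[u_j,4u_j]\big)\le\PP\big(|U-\mu|\ge\mu/3\big)\le2e^{-\mu/27}\le2e^{-L\Phi/30}.
\]
There are at most $(en/k_0)^{k_0}\le e^{\Phi}$ sets of size at most $k_0$. So for large $d$, property (a) fails with probability at most $\frac12e^{-5\Phi}$.

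\subsection*{The probability of prescribed non-edges}

In the binomial model, we let $\cE$ be property (a). The pairs of $R$ are all non-edges with probability exactly $e^{-|R|/N}$, which gives (b).

In the configuration model, let $s=\lfloor L^2N\rfloor$ and $M=\lceil L^5N\rceil$. We let $\cE$ be the event that (a) holds and every set of at most $s$ vertices spans fewer than $M$ edges. Pair the half-edges of a fixed $s$-element set one by one. Each partner lies in the set with conditional probability at most $2s/n$. So the set spans at least $M$ edges with probability at most
\[
\binom{ds}{M}\Big(\frac{2s}{n}\Big)^M\le\Big(\frac{2es^2}{NM}\Big)^M\le\Big(\frac{2e}{L}\Big)^M\le e^{-M}.
\]
There are at most $e^{L^3N}$ such sets, so $\PP(\cE)\ge1-e^{-5\Phi}$.

To prove (b), let the pairs of $R$ lie in a set $S$ with $|S|\le s$. Order the vertices of $S$. Let $f_v$ be the number of pairs in $R$ joining $v$ to a later vertex, and put
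\[
r_v=\frac{\max(df_v-M,0)}{dn}\le\frac sn .
\]
We go through the half-edges of $S$ in the order of their vertices, and perform a test at each of them. If $M$ edges inside $S$ have already been revealed, then the test fails. Otherwise, at a half-edge of $v$, there are two cases.
\begin{itemize}
\item If it is unpaired, then we reveal its partner, and the test passes if the new edge is not in $R$. Half-edges of later vertices of $S$ can have been used only by edges inside $S$, so at least $df_v-M$ forbidden partners are still available. The test passes with conditional probability at most $1-r_v\le e^{-r_v}$.
\item If it is already paired, then the test is an independent coin toss, which passes with probability $e^{-r_v}$.
\end{itemize}
The probability that all tests pass is at most
\[
\exp\Big(-d\sum_{v\in S}r_v\Big)\le\exp\Big(-\frac{|R|}{N}+\frac{Ms}{n}\Big).
\]
On the other hand, take a pairing for which $\cE$ holds and no pair of $R$ is an edge. Then fewer than $M$ coins are tossed, and all the other tests pass. Given this pairing, all tests pass with probability at least $e^{-Ms/n}$. Hence the probability in (b) is at most $\exp(-|R|/N+2Ms/n)$. Since $2Ms/n\le4L^7N/d\le N$ for large $d$, this completes the proof.

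\end{document}
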